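\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\sk}{\mathfrak s}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Expansions for self-avoiding walks]{Expansions for self-avoiding walks in five or more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number $c_n$ of $n$-step nearest-neighbour self-avoiding walks on $\Z^d$, $d\ge5$, has an asymptotic expansion to all orders in $n^{-1/2}$, $\log n$ and $(-1)^n$. The same holds for all moments of the endpoint and for walks with a fixed endpoint. We compute the first corrections to $c_n$ and to the mean-square displacement and show that they do not vanish. This confirms the predicted correction-to-scaling exponent $(d-4)/2$ and the predicted logarithm in dimension six.
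\end{abstract}
\maketitle

\section{Introduction.}
Let $d\ge5$ and let $\omega=(\omega_0,\ldots,\omega_n)$ be a nearest-neighbour path in $\Z^d$ with $\omega_0=0$. The path is self-avoiding if its vertices are distinct. Denote by $c_n(x)$ the number of self-avoiding paths with $\omega_n=x$ and set
$$
c_n:=\sum_xc_n(x),\qquad R_n:=\frac1{c_n}\sum_x|x|^2c_n(x),\qquad \mu:=\lim_{n\to\infty}c_n^{1/n}.
$$
Hara and Slade \cite{HS1,HS2} proved, with the lace expansion of Brydges and Spencer \cite{BS}, that there are constants $A,D>0$ such that
\begin{equation}\label{eq:HS}
c_n=A\mu^n\bigl(1+O(n^{-\delta})\bigr),\qquad R_n=Dn\bigl(1+O(n^{-\delta/2})\bigr)
\end{equation}
for every $\delta<1/2$.

The theory of critical phenomena predicts that the error terms in \eqref{eq:HS} hide an infinite series of corrections to scaling. Such corrections for $d>4$ were studied by Guttmann \cite{Gut}. Expansions of this kind, with an additional alternating part, are assumed in the analysis of exact enumerations, see Clisby, Liang and Slade \cite{CLS}. Owczarek and Prellberg \cite[(1.18), (1.19)]{OP} conjectured that the leading non-analytic correction has relative order $n^{-(d-4)/2}$ for both $c_n$ and $R_n$, with a possible logarithm for $d=6$. We know of no proof of these predictions. In this paper we establish the expansions to all orders and identify their first terms.

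The exponent $(d-4)/2$ is easy to guess. A diffusive path of length $n$ has about $(n-m)m^{-d/2}$ loops of length $m$, and the sum of these numbers over $m$ is an affine function of $n$ plus a term of order $n^{2-d/2}$. This does not lead directly to an expansion, because short loops are not rare. We therefore start from the walk in which all loops of length at most $\tau$ are forbidden, where $\tau$ is a power of $n$ slightly smaller than $n$. This walk has an Edgeworth expansion. Its remaining loops are rare and can be removed by finitely many steps of inclusion--exclusion. The result is an expansion valid for $N\le n\le4N$, whose coefficients depend on $N$ in a way that we never compute. Since these ranges overlap, the coefficients have to converge.

\begin{theorem}\label{thm:exp}
Assume that $d\ge5$. Let $\psi:\Z^d\to\R$ be a polynomial or a function with finite support. Then there exist integers $j_0$, $l_j$ and real numbers $a_{jl}$, $b_{jl}$ such that, for every $M\ge1$,
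\begin{equation}\label{eq:exp}
\frac1{\mu^{n}}\sum_x\psi(x)c_n(x)=\sum_{j_0\le j\le 2M}\ \sum_{l=0}^{l_j}\bigl(a_{jl}+(-1)^nb_{jl}\bigr)\frac{\log^ln}{n^{j/2}}+o(n^{-M}),\quad n\to\infty.
\end{equation}
If $d$ is even then only even values of $j$ occur.
\end{theorem}

The choices $\psi=1$ and $\psi(x)=|x|^2$ give expansions for $c_n$ and $R_n$. The indicator of a neighbour of the origin gives an expansion for the number of self-avoiding polygons.

The first corrections are governed by one new constant, the second virial coefficient. It measures the number of translations which make one long walk intersect another.

\begin{theorem}\label{thm:first}
Assume that $d\ge5$. Let $\omega$ and $\omega'$ be independent uniformly distributed self-avoiding paths of length $n$. Then the limit
\begin{equation}\label{eq:v}
v:=\lim_{n\to\infty}n^{-2}\,\E\,\#\{\omega_s-\omega'_t:0\le s,t\le n\}
\end{equation}
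exists and is positive. With $\lambda:=v\,(d/(2\pi D))^{d/2}$ and some constants $C$, $D_0$ one has
\begin{align}
c_n&=A\mu^n\Bigl(1-\frac{4\lambda}{(d-2)(d-4)}\,n^{2-d/2}+O\bigl(n^{(3-d)/2}\log^Cn\bigr)\Bigr),\label{eq:c1}\\
R_n&=Dn+D_0+D\lambda\, r_d(n)+O\bigl(n^{(5-d)/2}\log^Cn\bigr),\label{eq:R1}
\end{align}
where $r_6(n)=-\log n$ and $r_d(n)=\frac{4}{(d-4)(d-6)}n^{3-d/2}$ for $d\ne6$.
\end{theorem}

For $d=5$ the relative corrections are $-\frac43\lambda n^{-1/2}$ and $-4\lambda n^{-1/2}$, so the ratio of their amplitudes equals $3$. The simulations in \cite{OP} detected the second of these corrections but not the first. For $d\ge7$ formula \eqref{eq:c1} shows that $c_n$ has no correction of relative order $1/n$.

The earlier rigorous results give upper bounds for the corrections. Besides \eqref{eq:HS}, the closest one is due to van der Hofstad and Slade \cite{vdHS}, whose inductive method gives the relative error $O(n^{-(d-4)/2})$ for sufficiently spread-out walks. Bolthausen and Ritzmann \cite{BR} proved local estimates for weakly self-avoiding walks. The recent papers \cite{DMPS,Liu,LS} concern the two-point function, in which the length of the walk is summed out.

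Our third result concerns the alternating, or antiferromagnetic, part of $c_n\mu^{-n}$. It is expected to have the order $n^{-d/2}$.

\begin{theorem}\label{thm:alt}
For $\psi=1$ one has $b_{jl}=0$ if $j<d$, and also if $j=d$ and $l\ge1$. Furthermore,
$$
\frac{c_{n+1}}{c_n}=\mu\Bigl(1+\frac{2\lambda+o(1)}{d-2}\,n^{1-d/2}\Bigr),
$$
and the sequence $c_{n+2}/c_n$ is strictly decreasing for large $n$.
\end{theorem}

We do not prove that $b_{d0}\neq0$, and we do not determine which logarithms are present at higher orders.

Several of our tools are borrowed. Walks with finite memory appear in \cite{BS}. Madras and Slade \cite[Section 6.8]{MS} took the memory to be a power of $n$ in order to bound $c_n(x)$ in high dimensions. The analysis of Gaussian integrals by sectors and analytic continuation goes back to Hepp \cite{Hepp} and Speer \cite{Speer}. Lemma~\ref{lem:glue} is a variant of an argument of Campanato \cite{Camp}, and the exchange of steps in Lemma~\ref{lem:zeros} is modelled on Kesten's proof of his ratio theorem \cite{Kesten}. Denisov, Tarasov and Wachtel \cite{DTW} substitute Edgeworth expansions into an exact convolution identity for conditioned random walks, and they also use the differentiation device of Subsection~\ref{sec:alt}.

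\vspace{6pt}
\textbf{Organisation of the paper.} Section~\ref{sec:lace} contains the facts on the lace expansion that we need. In Section~\ref{sec:memory} we state expansions for walks with finite memory, which are proved at the end, in Section~\ref{sec:props}. Section~\ref{sec:class} contains two analytic lemmas. Theorem~\ref{thm:exp} is proved in Section~\ref{sec:exp}, and Theorems~\ref{thm:first} and~\ref{thm:alt} are proved in Section~\ref{sec:first}.

\section{Some properties of the lace expansion}\label{sec:lace}
For a path $\omega$ we write $|\omega|$ for its length and $x(\omega)$ for its endpoint. Its piece between the times $s$ and $t$, translated to start at the origin, is $\omega[s,t]$. The \emph{size} of $\omega$ is
$$
S(\omega):=|\omega|+(\diam\omega)^2 .
$$
For $\tau\in\{2,3,\ldots,\infty\}$ define
$$
w^\tau(\omega):=\mu^{-|\omega|}\one\{\omega_s\neq\omega_t\text{ whenever }0<t-s\le\tau\}.
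$$
Let $u^\tau_n(x)$ be the total weight $w^\tau$ of the $n$-step paths ending at $x$, and let $u^\tau_n:=\sum_xu_n^\tau(x)$. We omit the index $\tau=\infty$, so that $u_n=c_n\mu^{-n}$. The weight $w^\tau(\omega)$ decreases in $\tau$ and equals $w(\omega)$ for $|\omega|\le\tau$. It is at most the product of the weights of any pieces into which $\omega$ is cut. The positive constants $c$, $C$ never depend on $\tau$.

By subadditivity and \eqref{eq:HS}, $1\le u_n\le C$. Put $G_\zeta(x):=\sum_nu_n(x)\zeta^n$. We use two further known estimates, both valid for all $d\ge5$:
\begin{gather}
B:=\sum_{x\ne0}G_1(x)^2\le0.493,\label{eq:bubble}\\
G_\zeta(x)\le C(1+|x|)^{2-d}e^{-c|x|\sqrt{1-\zeta}},\qquad \tfrac12\le\zeta<1.\label{eq:G}
\end{gather}
The first is the computer-assisted bound of \cite{HS2}, see also \cite[Proposition 1.3]{Hara}. The second is \cite[Theorem 1.3]{Liu}, combined with the fact that the correlation length is of order $(1-\zeta)^{-1/2}$, see \cite{HS1}.

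\begin{lemma}\label{lem:lines}
For all $x$ and $T>0$, the paths with $x(\omega)=x$, $|\omega|\le\tau$ and $S(\omega)\ge T$ have total weight $w$ at most $CT^{-4/3}e^{-c\sqrt{T/\tau}}$.
\end{lemma}
\begin{proof}
Since $G_1$ is bounded, we may assume that $T$ is large. Taking $\zeta=1-1/(2m)$ in \eqref{eq:G}, we get $u_j(x)\le Ce^{-c|x|/\sqrt m}$ for $j\le m$. A path of diameter at least $R$ visits a point with $|x|\ge R/2$. Cutting it there, we obtain
\begin{equation}\label{eq:diam}
\sum_{|\omega|\le m,\ \diam\omega\ge R}w(\omega)\le Cm^Ce^{-cR/\sqrt m}.
\end{equation}
Next, cutting a path at two arbitrary times and using Young's inequality and \eqref{eq:G},
$$
\sum_mm^2u_m(x)\zeta^m\le2\,G_\zeta*G_\zeta*G_\zeta(x)\le2\|G_\zeta\|_{3/2}^3\le C(1-\zeta)^{-1/2}.
$$
Summation over dyadic intervals gives $\sum_{m\ge T}u_m(x)\le CT^{-3/2}$. We use this for lengths above $T^{14/15}$ and \eqref{eq:diam} for the other lengths. The weight in question is then at most $CT^{-7/5}$, which suffices for $T\le2\tau$. For $T>2\tau$ it is also at most $CT^Ce^{-c\sqrt{T/\tau}}$, by \eqref{eq:diam}. A suitable weighted geometric mean of these two bounds gives the claim.
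\end{proof}

For $s<t$ put $U_{st}:=-\one\{\omega_s=\omega_t,\ t-s\le\tau\}$. For a path of length $m\ge1$ define
$$
f^\tau(\omega):=\mu^{-m}\sum_{\mathcal G}\prod_{(s,t)\in\mathcal G}U_{st}.
$$
Here $\mathcal G$ runs over the sets of pairs $0\le s<t\le m$ such that the open intervals $(s,t)$ cover $\{1,\ldots,m-1\}$. Thus a single step has weight $1/\mu$, and $f^\tau(\omega)=f(\omega)$ for $|\omega|\le\tau$. Expanding $\prod(1+U_{st})$ and cutting at the uncovered times, we get the lace expansion
\begin{equation}\label{eq:renewal}
w^\tau(\omega)=\sum_{0=t_0<t_1<\cdots<t_l=|\omega|}\ \prod_{i=1}^lf^\tau(\omega[t_{i-1},t_i]).
\end{equation}
The pieces that carry the weight $f^\tau$ will be called \emph{blocks}.

We recall the standard bound for blocks of length at least two, see \cite[Chapters 3 and 4]{Slade}. The sum over $\mathcal G$ is resummed into a sum over laces, all of whose edges $(s,t)$ satisfy $\omega_s=\omega_t$ and $t-s\le\tau$. The endpoints of a lace with $\nu\ge2$ edges cut $\omega$ into $2\nu-1$ \emph{lines}. For $\nu=1$ we take as lines the first step and the rest of the path. Every line lies inside an edge, so its length is at most $\tau$. The absolute value of the contribution of a lace is at most the product of the weights $w$ of its lines. Moreover:

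\begin{itemize}
\item[(D)] Fix $\nu$ and one of the lines. Replace the sum over this line by the factor $1$, whatever its displacement, and sum the weights $w$ of the other lines subject to the coincidences prescribed by the lace. The result is at most $C\kappa^\nu$, where $\kappa:=\sqrt{B(1+B)}$.
\end{itemize}

This is \cite[Lemma 4.6]{Slade}, which bounds the diagram by the supremum norm of any one line times the $\ell^2$-norms of the others. For $\nu\ge2$ at most $\nu-2$ lines can have length zero and need the factor $\sqrt{1+B}$ in place of $\sqrt B$. The case $\nu=1$ is immediate. By \eqref{eq:bubble}, $\kappa<1$.

\begin{lemma}\label{lem:blocks}
There exists $\delta_0\in(0,1)$ such that, for all $\tau\le\infty$ and $T\ge1$,
$$
\sum_{S(\omega)\ge T}|f^\tau(\omega)|e^{\delta_0|\omega|/\tau}\le CT^{-4/3}e^{-c(T/\tau)^{1/4}}.
$$
\end{lemma}
\begin{proof}
For a lace with $\nu$ edges we have $|\omega|\le\nu\tau$, and one of the at most $2\nu$ lines has size at least $T/(4\nu^2)$. By (D) and Lemma~\ref{lem:lines}, the blocks of length at least two contribute at most
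$$
C\sum_{\nu\ge1}\nu(\kappa e^{\delta_0})^\nu(T/\nu^2)^{-4/3}e^{-c\sqrt{T/\tau}/\nu}.
$$
Choose $\delta_0$ with $\kappa e^{\delta_0}<1$ and use $\nu+\sqrt{T/\tau}/\nu\ge2(T/\tau)^{1/4}$.
\end{proof}

Suppose that some steps of $[0,n]$ are marked. In \eqref{eq:renewal} fix the blocks which contain marked steps, and resum the others by \eqref{eq:renewal} again. This gives
\begin{equation}\label{eq:cut}
w^\tau(\omega)=\sum_{\mathcal I}\prod_{I\in\mathcal I}f^\tau(\omega[I])\prod_{I'\in\mathcal I'}w^\tau(\omega[I']).
\end{equation}
Here $\mathcal I$ runs over the families of intervals without common steps such that each interval contains a marked step and every marked step is covered. The family $\mathcal I'$ consists of the complementary intervals.

\begin{lemma}\label{lem:cut}
Assume that the number of marked steps and the numbers $u_m^\tau$, $m\le n$, are bounded by a constant. Then the absolute values of the terms in \eqref{eq:cut}, summed over $\mathcal I$ and over all $n$-step paths, add up to at most $C$. The terms with a block of size at least $T$ contribute at most $CT^{-1/3}e^{-c(T/\tau)^{1/4}}$.
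\end{lemma}
\begin{proof}
There are boundedly many ways to group the marked steps into blocks. For every block choose its path $\gamma$ and the position in $\gamma$ of its first marked step. This determines the lengths of the complementary pieces, and each of them has bounded total weight. The sum over a block is at most $\sum_\gamma|\gamma||f^\tau(\gamma)|$, and Lemma~\ref{lem:blocks} bounds this sum and its tail.
\end{proof}

We shall often mark the first and the last step of a window $[t-\rho,t+\rho]$. The blocks containing these steps, together with the piece between them, form a path $\gamma$ in which the time $t$ has a position $i$, $\rho\le i\le|\gamma|-\rho$. The weight of this pointed path is
$$
W^\tau_\rho(\gamma,i):=f^\tau(\gamma)+\sum_{i-\rho<i_1\le i_2<i+\rho}f^\tau(\gamma[0,i_1])\,w^\tau(\gamma[i_1,i_2])\,f^\tau(\gamma[i_2,|\gamma|]).
$$
The proof of Lemma~\ref{lem:cut} shows that, uniformly in $2\rho\le\tau$,
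\begin{equation}\label{eq:W}
\sum_{\gamma,i}|W^\tau_\rho(\gamma,i)|\le C,\qquad \sum_{\gamma,i}|W^\tau_\rho(\gamma,i)-W_\rho(\gamma,i)|\le C\tau^{-1/3}.
\end{equation}
Let $\E_n$ denote the mean over self-avoiding paths of length $n$.

\begin{lemma}\label{lem:mix}
Fix $\rho$ and a function $g$ on paths of length $2\rho$. Put $g_t:=g(\omega[t-\rho,t+\rho])$ and $\langle g\rangle:=A\sum_{\gamma,i}W_\rho(\gamma,i)g(\gamma[i-\rho,i+\rho])$. Then $\E_ng_t\to\langle g\rangle$ as $t,n-t\to\infty$, and $\E_ng_sg_t\to\langle g\rangle^2$ as $s,t-s,n-t\to\infty$.
\end{lemma}
\begin{proof}
Mark the first and the last step of each window. By Lemma~\ref{lem:cut}, blocks longer than $T$ contribute $O(T^{-1/3})$. The other terms have two, respectively three, complementary pieces outside the windows, and the lengths of these pieces tend to infinity. Their total weights tend to $A$, and so does the normalisation $u_n$. Finally let $T\to\infty$.
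\end{proof}

\section{Asymptotic expansions for walks with finite memory}\label{sec:memory}
Put $\sigma^2:=D/d$, $\bpi:=(\pi,\ldots,\pi)$ and $\hat u^\tau_m(p):=\sum_xu_m^\tau(x)e^{ip\cdot x}$ for $p\in(\R/2\pi\Z)^d$. The two propositions below are proved in Section~\ref{sec:props}, using only Section~\ref{sec:lace}.

\begin{proposition}\label{prop:pole}
There exists $p_0>0$ such that the following holds for all large finite $\tau$ and all $m\ge0$.
\begin{enumerate}
\item[(i)] For $|p|\le p_0/\sqrt\tau$,
$$
\hat u_m^\tau(p)=Z_\tau(p)e^{-mE_\tau(p)}+O(\tau^3e^{-cm/\tau}),
$$
where $Z_\tau$ and $E_\tau$ are smooth, real and invariant under the symmetries of the lattice. The first two derivatives of the remainder obey the same bound.
\item[(ii)] If the distance from $p$ to $\{0,\bpi\}$ is at least $p_0/\sqrt\tau$ then $\hat u^\tau_m(p)=O(\tau e^{-cm/\tau})$.
\item[(iii)] As $\tau\to\infty$, $Z_\tau(q/\sqrt\tau)\to A$ and $\tau E_\tau(q/\sqrt\tau)\to\sigma^2|q|^2/2$, uniformly on $|q|\le p_0$ and with all derivatives. Moreover, $E_\tau(0)=O(\tau^{-4/3})$.
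\end{enumerate}
\end{proposition}

Set $\sigma_\tau^2:=\partial_1^2E_\tau(0)$, so that $\sigma_\tau\to\sigma$. Let $\varphi_m$ be the centred Gaussian density on $\R^d$ with covariance $\sigma^2_\tau mI$. Let $\Lambda$ be the lattice of all $(m,x)\in\Z\times\Z^d$ whose coordinates have an even sum.

\begin{proposition}\label{prop:edge}
Fix $\theta\in(0,1/4)$ and $M\ge1$. For all large $\tau$ there is a polynomial $Q_\tau$ in $m$, $1/m$ and $x$, of degree at most $C$ and with coefficients bounded by $\tau^C$, such that
\begin{equation}\label{eq:edge}
\sum_x\bigl|u^\tau_m(x)-\one_\Lambda(m,x)Q_\tau(m,x)\varphi_m(x)\bigr|\le C\tau^{-M},\qquad\tau^{1+\theta}\le m\le\tau^{5/4}.
\end{equation}
In the same range of $m$, uniformly in $x$,
\begin{equation}\label{eq:llt}
u^\tau_m(x)=2Z_\tau(0)\one_\Lambda(m,x)\varphi_m(x)+O\bigl(m^{-d/2}(\tau/m+\tau^{-1/12})\bigr).
\end{equation}
\end{proposition}

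\begin{corollary}\label{cor:bounds}
For all $\tau\le\infty$, $1\le m\le\tau^{5/4}$ and $M\ge1$,
$$
u_m^\tau\le C,\qquad\sup_xu_m^\tau(x)\le Cm^{-d/2},\qquad\sum_{|x|>\sqrt m\log m}u^\tau_m(x)\le C_Mm^{-M}.
$$
\end{corollary}
\begin{proof}
We may assume that $m$ is large and, by monotonicity, that $\tau=\lceil m^{4/5}\rceil$. Then both propositions apply, with $\theta=1/8$.
\end{proof}

\section{Expansions in powers and logarithms}\label{sec:class}
Let $\mathcal P$ be the linear span of the functions $X^\beta\log^lX$, where $l\ge0$ is an integer, $\beta\in\frac12\Z$ for odd $d$ and $\beta\in\Z$ for even $d$. Fix a smooth function $\chi:\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.

Let $r\ge1$, $q\ge0$, and let $\ba_1,\ldots,\ba_r$ span $\R^q$. For $m\in(0,\infty)^r$ put
$$
\Gamma(m):=\sum_{h=1}^rm_h\ba_h\ba_h^{T}.
$$
Fix $\alpha\in\Z^r$ and a polynomial $P$ in the entries of a $q\times q$ matrix. For a positive semidefinite matrix $U$ define
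\begin{equation}\label{eq:I}
I(X):=\int_{m_1+\cdots+m_r=X}\frac{m^\alpha P(\Gamma^{-1})\,e^{-\tr(U\Gamma^{-1})}}{(\det\Gamma)^{d/2}}\prod_{h=1}^r\chi(m_h)\,dm_1\cdots dm_{r-1}.
\end{equation}
For $q=0$ the factors containing $\Gamma$ are omitted.

\begin{lemma}\label{lem:mellin}
For every $M\ge1$ there exist a constant $C$ and finitely many functions $X^\beta\log^lX$ in $\mathcal P$, all independent of $U$, with the following property. For $X\ge1$ the integral $I(X)$ differs from a linear combination of these functions by at most $C(1+\|U\|)^CX^{-M}$. The coefficients of this combination are bounded by $C(1+\|U\|)^C$.
\end{lemma}
\begin{proof}
The function $I$ is continuous, vanishes for $X\le1$ and grows at most polynomially. For large $\operatorname{Re}z$, its Mellin transform $\int X^{-z-1}I(X)\,dX$ is the integral over $(0,\infty)^r$ of the integrand in \eqref{eq:I} multiplied by $(m_1+\cdots+m_r)^{-z-1}$. We split this integral according to the order of the $m_h$. After relabelling, it suffices to consider the sector $m_1\ge\cdots\ge m_r$. There we put
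$$
t_h:=\frac{m_{h+1}}{m_h}\ \ (h<r),\qquad\Theta:=1+t_1+t_1t_2+\cdots+t_1\cdots t_{r-1},\qquad t_r:=\frac1{\Theta m_r}.
$$
Then
$$
\frac1{m_h}=\Theta\,t_h\cdots t_r,\qquad\frac1{m_1+\cdots+m_r}=t_1\cdots t_r,\qquad\prod_h\frac{dm_h}{m_h}=\prod_h\frac{dt_h}{t_h}.
$$
The factor $\chi(m_r)$ vanishes for $t_r\ge1$, so we integrate over the cube $[0,1]^r$. Each $\chi(m_h)$ is a smooth function on the closed cube.

We claim that $\Gamma^{-1}$ is also smooth there. Write $m_J:=\prod_{h\in J}m_h$, and call $J$ a basis if $(\ba_h)_{h\in J}$ is a basis of $\R^q$. By the Cauchy--Binet formula, $\det\Gamma$ is a linear combination, with positive coefficients, of the $m_J$ over all bases. Let $J_0$ consist of the indices $h$ for which $\ba_h$ is not in the span of its predecessors. The $i$-th smallest element of any basis $J$ is at least the $i$-th smallest element of $J_0$. Hence $m_J/m_{J_0}$ is a monomial in $t$, and $\det\Gamma/m_{J_0}$ is a polynomial which is strictly positive on the closed cube. By the same formula, each cofactor of $\Gamma$ is a linear combination of products $m_J/m_h$ with $h\in J$ and $J$ a basis. Since $1/m_h$ is a polynomial in $t$, the claim follows.

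The contribution of the sector is therefore
$$
\int_{[0,1]^r}\Psi(t)\prod_{h=1}^rt_h^{z+\beta_h-1}\,dt,\qquad\beta_h\in\Z+\tfrac d2\Z,
$$
where $\Psi$ is smooth and vanishes to infinite order at $t_r=1$. As $\tr(U\Gamma^{-1})\ge0$, the derivatives of $\Psi$ of order $k$ are bounded by $C_k(1+\|U\|)^k$. Integrate by parts $K\ge2$ times in every variable. This continues the transform meromorphically to $\operatorname{Re}z>-K-\min_h\beta_h$. The poles lie in $\Z+\frac d2\Z$ and have order at most $r$. There are no boundary terms at $t_r=1$. So in vertical strips, away from the poles, the transform is at most $C(1+\|U\|)^{rK}(1+|z|)^{-2}$. It remains to apply the Mellin inversion formula and to move the contour to $\operatorname{Re}z=-\lceil M\rceil-1/4$.
\end{proof}

The next lemma turns approximations on overlapping intervals into one expansion.

\begin{lemma}\label{lem:glue}
Let $\mathcal V\subset\mathcal P$ be a finite-dimensional space and let $M\in\R$. Let $y_n$ be defined for all large $n$, or for all large $n$ of one parity. Assume that for every large $N=2^i$ there exists $P_N\in\mathcal V$ such that
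$$
|y_n-P_N(n)|\le CN^{-M},\qquad N\le n\le4N.
$$
Then for $\beta>-M$ the coefficient of $X^\beta\log^lX$ in $P_N$ converges to a limit $y_{\beta l}$, and
$$
y_n=\sum_{\beta>-M}\sum_ly_{\beta l}\,n^\beta\log^ln+O(n^{-M}\log^Cn).
$$
\end{lemma}
\begin{proof}
After enlarging $\mathcal V$ we may assume that it is spanned by functions $X^\beta\log^lX$ and is invariant under dilations. The function $X\mapsto(P_{2N}-P_N)(NX)$ belongs to $\mathcal V$ and is $O(N^{-M})$ on a grid of mesh at most $2/N$ in $[2,4]$. On $\mathcal V$ the norms of $C[2,4]$ and $C^1[2,4]$ are equivalent. So this function is $O(N^{-M})$ on the whole interval, and so are its coefficients. Consequently, the coefficient of $X^\beta\log^lX$ in $P_{2N}-P_N$ is $O(N^{-M-\beta}\log^CN)$.

We sum this bound over dyadic $N$. For $\beta>-M$ the coefficient in $P_N$ is within $O(N^{-M-\beta}\log^CN)$ of a limit. For $\beta\le-M$ the coefficient itself is $O(N^{-M-\beta}\log^{C+1}N)$.
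\end{proof}

\section{Asymptotic expansions to all orders}\label{sec:exp}
\subsection{Long loops}
Fix $\varepsilon\in(0,1/30]$. For large $N$ we set
$$
\rho:=\lceil N^{1-2\varepsilon}\rceil,\qquad\tau:=2\rho,\qquad L:=N^{1-\varepsilon},
$$
and we consider $N\le n\le4N$. Then $\tau^{1+\varepsilon}\le L$ and $4N\le\tau^{5/4}$. So Corollary~\ref{cor:bounds} and Lemma~\ref{lem:cut} apply to all lengths up to $4N$, and Proposition~\ref{prop:edge} applies to all lengths in $[L,4N]$. Constants may depend on $\varepsilon$, $\psi$ and the required precision, but not on $N$ or $n$. A quantity is \emph{negligible} if it is $O(N^{-K})$ for every $K$.

A \emph{long loop} of an $n$-step path is a pair $(s,t)$ with $t-s>\tau$ and $\omega_s=\omega_t$. Long loops come in clusters, so we count only some of them. We call a long loop $(s,t)$ \emph{leading} if there is no lexicographically smaller long loop $(s',t')$ with $|s'-s|\le\rho$ and $|t'-t|\le\rho$. Let $Y$ be the number of leading loops. The smallest long loop is leading, and therefore
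\begin{equation}\label{eq:Y0}
w(\omega)=w^\tau(\omega)\one\{Y=0\}.
\end{equation}

Let $Y_J$ be the number of $J$-tuples of long loops whose right ends are more than $\rho$ apart from each other, or whose left ends are. We claim that
\begin{equation}\label{eq:YJ}
\sum_{|\omega|=n}w^\tau(\omega)Y_J\le C_J\Delta^J,\qquad\text{where }\Delta:=N^2\rho^{-d/2}\le N^{-1/3}.
\end{equation}
By time reversal it suffices to consider right ends. Fix the $2J$ times, cut the path at all $t_i-\rho$ and $t_i$, and sum over the pieces from the last to the first. Since $s_i<t_i-\rho$, the displacement of $\omega[t_i-\rho,t_i]$ is prescribed by the earlier pieces. By Corollary~\ref{cor:bounds} such a piece contributes at most $C\rho^{-d/2}$, and every other piece contributes at most $C$. This proves \eqref{eq:YJ}.

\begin{lemma}\label{lem:many}
For every integer $M\ge1$ one can choose $k$ and $\varepsilon$ such that
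$$
\sum_{|\omega|=n}w^\tau(\omega)\binom Yk\le CN^{-M}.
$$
\end{lemma}
\begin{proof}
Take $J=3(M+1)$, $k=4J^2$ and $\varepsilon=1/(4k)$. Divide the time axis into cells $[i\rho,(i+1)\rho)$. Each pair of cells carries at most one leading loop. Hence $Y\le CN^{4\varepsilon}$ and $\binom Yk\le CN$. If $Y\ge k$, then either the left ends or the right ends of the leading loops meet at least $2J$ cells. Among these cells there are $J$ whose indices have the same parity, so $Y_J\ge1$. Thus $\binom Yk\le CNY_J$, and \eqref{eq:YJ} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exp}}
By linearity we may assume that $\psi$ is a polynomial or the indicator of a point. Define
$$
T_j(n):=\sum_{|\omega|=n}w^\tau(\omega)\psi(\omega_n)\binom Yj.
$$

\begin{lemma}\label{lem:T}
For all $j\ge0$, $\varepsilon$ and $M$ there exists a finite-dimensional space $\mathcal V\subset\mathcal P$ with the following property. For every large $N$ and either parity there is $P_N\in\mathcal V$ such that $|T_j(n)-P_N(n)|\le CN^{-M}$ for all $n\in[N,4N]$ of this parity.
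\end{lemma}
\begin{proof}
\emph{Step 1: skeletons.} Write $\binom Yj$ as the sum, over all lexicographically increasing sequences of pairs $(s_1,t_1),\ldots,(s_j,t_j)$, of the indicator that these pairs are leading loops. Around each of the $2j$ times take the window of radius $\rho$, intersected with $[0,n]$. Mark the first and the last step of every window and apply \eqref{eq:cut}. This cuts the path into at most $8j+1$ pieces.

A complementary piece contains no marked step. So it either lies inside a window or has no step in common with any window. In the second case we call it a \emph{link}. For every link, of length $m$ say, insert
$$
1=\chi(m/L)+\bigl(1-\chi(m/L)\bigr)
$$
and expand the product. The link is called \emph{long} if the first term is chosen. Long links are longer than $L$, and all other complementary pieces are shorter than $2L$.

The \emph{skeleton} $\sk$ of a term is what remains when we forget the lengths and the paths of its long links. It consists of the ordered list of the pieces and their types, the paths in all pieces other than long links, and the positions of the $s_i$ and $t_i$ in these paths. Let $r$ be the number of long links. Let $\ell$ be the total length of the other pieces, and let $W(\sk)$ be the product of their weights, including the factors $1-\chi$.

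No window shares a step with a long link. Hence, if we replace the long links by arbitrary paths of lengths greater than $L$, all windows and marked steps keep their positions in the other pieces. We obtain again a term of the expansion, for the resulting value of $n$, and it has the same skeleton.

The pair $(s_i,t_i)$ is a leading loop if and only if $\omega_{s_i}=\omega_{t_i}$ and the following two conditions hold:
\begin{itemize}
\item $t_i-s_i>\tau$;
\item no smaller pair $(s',t')$, with $s'$ and $t'$ in the windows of $s_i$ and $t_i$, satisfies $t'-s'>\tau$ and $\omega_{s'}-\omega_{s_i}=\omega_{t'}-\omega_{t_i}$.
\end{itemize}
These two conditions depend only on $\sk$. Indeed, if a long link lies between $s_i$ and $t_i$, then the inequalities for the time differences hold automatically, because $L>\tau$. The lexicographic order of the $j$ pairs also depends only on $\sk$. We keep the skeletons which satisfy all these conditions. In terms of the displacements $x_1,\ldots,x_r$ of the long links, the remaining conditions $\omega_{s_i}=\omega_{t_i}$ read
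\begin{equation}\label{eq:constr}
\sum_{h=1}^r\ba_h(i)x_h=-y_i\quad\text{for all }i,
\end{equation}
and $\omega_n=y_0+x_1+\cdots+x_r$. The numbers $\ba_h(i)\in\{0,1\}$ and the vectors $y_i$ are determined by $\sk$.

We now discard the skeletons that contain a path of size greater than $L\log^3N$. For fixed $n$ there are at most $N^C$ choices of all times and lengths, and $|\psi(\omega_n)|\le N^C$. So the error is negligible: for blocks by Lemma~\ref{lem:blocks}, and for the other pieces by the last bound of Corollary~\ref{cor:bounds}, applied at each time between $\sqrt L$ and $2L$. The remaining skeletons satisfy
\begin{equation}\label{eq:sk}
\ell+\max_i|y_i|^2\le CL\log^3N,\qquad\sum_\sk|W(\sk)|\le N^{C_0},
\end{equation}
where $C_0$ depends only on $j$. As $\ell<N$, only $r\ge1$ matters. The set of these skeletons depends on $N$ but not on $n$. Up to a negligible error, $T_j(n)=\sum_\sk W(\sk)T_\sk(n)$, where
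$$
T_\sk(n):=\sum_{m_1+\cdots+m_r=n-\ell}\ \sum_{x_1,\ldots,x_r:\ \eqref{eq:constr}}\psi\Bigl(y_0+\sum_hx_h\Bigr)\prod_{h=1}^r\chi(m_h/L)\,u^\tau_{m_h}(x_h).
$$
By \eqref{eq:sk} it suffices to prove the claim for $T_\sk$, uniformly in $\sk$, with $M':=M+C_0$ in place of $M$.

\emph{Step 2: from sums to integrals.} If $\psi$ is the indicator of a point, we treat it as one more equation in \eqref{eq:constr}. Thus we may assume that $\psi$ is a polynomial. If \eqref{eq:constr} has no real solution then $T_\sk=0$. Otherwise we delete the redundant equations, after which the vectors $\ba_h$ span $\R^q$ for some $q\ge0$. Only finitely many systems $(\ba_h)$ can occur.

Apply \eqref{eq:edge} with a sufficiently large exponent. With an error $O(N^{-M'})$, the sum $T_\sk(n)$ becomes the sum of
$$
H(m,x):=\psi\Bigl(y_0+\sum_hx_h\Bigr)\prod_{h=1}^r\chi(m_h/L)\,Q_\tau(m_h,x_h)\varphi_{m_h}(x_h)
$$
over the points of $\Lambda^r$ in the affine space $V_n$ defined by $\sum_hm_h=n-\ell$ and \eqref{eq:constr}. We put $H=0$ if some $m_h\le L$. The set $\Lambda^r\cap V_n$ is either empty or a translate of a lattice which has full rank in $V_n$ and depends only on $(\ba_h)$. Which case occurs depends only on $\sk$ and the parity of $n$, as one sees by changing $m_1$ by $2$. In the first case there is nothing to prove.

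On $V_n$, the derivatives of $H$ of order $K$ are bounded by
$$
C_KN^CL^{-K/2}\exp\Bigl(-c\sum_h|x_h|^2/N\Bigr)\prod_h\one\{L\le m_h\le4N\},
$$
where $C$ does not depend on $K$. Indeed, a derivative in $m_h$ gains a factor $1/L$, and a derivative of $\varphi_{m_h}$ in $x_h$ gains a factor $L^{-1/2}$. Only a bounded number of derivatives in $x$ can act on the polynomial factors. By the Poisson summation formula, the sum of $H$ equals a constant times $\int_{V_n}H$, up to a negligible error. The constant depends only on $(\ba_h)$.

\emph{Step 3: the Gaussian integral.} Fix $m$ and regard the $x_h$ as independent Gaussian vectors with densities $\varphi_{m_h}$. The left-hand side of \eqref{eq:constr} has at the point $(-y_i)$ the density
$$
(2\pi\sigma_\tau^2)^{-qd/2}(\det\Gamma(m))^{-d/2}e^{-L\tr(U\Gamma(m)^{-1})},\qquad U_{ii'}:=\frac{y_i\cdot y_{i'}}{2\sigma_\tau^2L}.
$$
The matrix $U$ is positive semidefinite, and $\|U\|\le C\log^3N$ by \eqref{eq:sk}. Conditionally on \eqref{eq:constr}, the vectors $x_h$ are Gaussian with means $-m_h\ba_h^T\Gamma^{-1}y$ and covariances
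$$
\sigma_\tau^2\bigl(m_h\one\{h=h'\}-m_hm_{h'}\ba_h^T\Gamma^{-1}\ba_{h'}\bigr)I.
$$
So their conditional moments are polynomials in $m$, $\Gamma^{-1}$ and $y$. Now rescale $m$ by the factor $L$. We find that $\int_{V_n}H$ is a linear combination of integrals \eqref{eq:I} evaluated at $X=(n-\ell)/L$. The data $(\ba_h)$, $\alpha$, $P$ come from a fixed finite list. The coefficients are $O(N^C)$ and do not depend on $n$.

Since $X\ge N^\varepsilon/2$, we can apply Lemma~\ref{lem:mellin} with an exponent so large that the total error is $O(N^{-M'})$. In each resulting term we write
$$
X^\beta\log^lX=L^{-\beta}n^\beta(1-\ell/n)^\beta\bigl(\log n-\log L+\log(1-\ell/n)\bigr)^l
$$
and expand in powers of $\ell/n=O(N^{-\varepsilon}\log^3N)$. A fixed number of terms gives again the error $O(N^{-M'})$. The result belongs to a subspace of $\mathcal P$ which is finite-dimensional and independent of $N$ and $\sk$.
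\end{proof}

We can now finish the proof of the theorem. By the Bonferroni inequalities,
$$
\Bigl|\one\{Y=0\}-\sum_{j<k}(-1)^j\binom Yj\Bigr|\le\binom Yk.
$$
Recall that $|\psi(\omega_n)|$ is bounded by a fixed power of $N$. By \eqref{eq:Y0} and Lemma~\ref{lem:many}, for every $M$ we can choose $k$ and $\varepsilon$ so that
$$
\sum_x\psi(x)u_n(x)=\sum_{j<k}(-1)^jT_j(n)+O(N^{-M-1}),\qquad N\le n\le4N.
$$
Lemmas~\ref{lem:T} and~\ref{lem:glue} show that, along each parity, the left-hand side equals an element of $\mathcal P$ up to $o(n^{-M})$. The functions $n^\beta\log^ln$ form an asymptotic scale, so the expansions for different $M$ are consistent. The half-sum and the half-difference of the two expansions give \eqref{eq:exp}.\qed

\section{Calculation of the first corrections}\label{sec:first}
\subsection{The constant $v$}
For two paths $\gamma,\gamma'$ of length $2\rho$, let $\eta_\rho(\gamma,\gamma')$ be the indicator that no pair $(i,i')$ which is lexicographically smaller than $(\rho,\rho)$ satisfies $\gamma_i-\gamma_\rho=\gamma'_{i'}-\gamma'_\rho$. Put
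$$
K^\tau_\rho:=\sum_{\gamma,i}\sum_{\gamma',i'}W^\tau_\rho(\gamma,i)W^\tau_\rho(\gamma',i')\,\eta_\rho\bigl(\gamma[i-\rho,i+\rho],\gamma'[i'-\rho,i'+\rho]\bigr).
$$

\begin{lemma}\label{lem:v}
The limit \eqref{eq:v} exists and is positive, and $A^2K^{2\rho}_\rho\to v$ as $\rho\to\infty$.
\end{lemma}
\begin{proof}
The cardinality in \eqref{eq:v} is the number of pairs $(s,t)$ for which no smaller pair $(s',t')$ satisfies
\begin{equation}\label{eq:quad}
\omega_{s'}-\omega_s=\omega'_{t'}-\omega'_t.
\end{equation}
With $i=|s'-s|$ and $j=|t'-t|$, the probability of \eqref{eq:quad} is at most $C\sum_xu_i(x)u_j(x)$. The sum of these bounds over $i$ and $j$ is $C(1+B)$. So, uniformly in $s$, $t$ and $n$, the restriction to $i,j\le\rho$ changes the probability that $(s,t)$ is counted by a quantity which vanishes as $\rho\to\infty$. By Lemma~\ref{lem:mix}, the restricted probability tends to $A^2K^\infty_\rho$ when $s,n-s,t,n-t\to\infty$. Therefore $v$ exists and equals $\lim A^2K^\infty_\rho$. By \eqref{eq:W}, $K^{2\rho}_\rho-K^\infty_\rho\to0$.

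The expected number of quadruples satisfying \eqref{eq:quad} is at most $Cn^2$. By the Cauchy--Schwarz inequality, the cardinality in \eqref{eq:v} is at least $n^4$ divided by the number of these quadruples. Jensen's inequality gives $v\ge1/C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:first}}
We use the notation of Section~\ref{sec:exp} with $\varepsilon=1/(100d)$. Let $\pr$ be the probability measure on $n$-step paths proportional to $w^\tau$, and let $R^\tau_n:=\E|\omega_n|^2$. Write $Z:=Z_\tau(0)$. By Proposition~\ref{prop:pole}, up to negligible errors,
\begin{equation}\label{eq:affine}
u^\tau_m=Ze^{-mE_\tau(0)},\qquad R^\tau_m=d\sigma_\tau^2m+D_\tau,\qquad L\le m\le4N,
\end{equation}
where $D_\tau=O(\tau)$ and $mE_\tau(0)=O(N^{-\varepsilon})$.

Two different leading loops have their left ends or their right ends more than $\rho$ apart. Hence \eqref{eq:YJ} gives $\E Y\le C\Delta$ and $\E\binom Y2\le C\Delta^2$, where $\Delta^2\le N^{2-d/2-1/4}$. Put $\xi:=|\omega_n|^2-R^\tau_n$. By Corollary~\ref{cor:bounds}, $|\xi|\le CN\log^2N$ outside an event of negligible probability. Since $u_n=u_n^\tau\pr(Y=0)$ and $R_n=R_n^\tau+\E[\xi\mid Y=0]$, we obtain
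\begin{equation}\label{eq:oneloop}
\log u_n=\log u_n^\tau-\E Y+O(\Delta^2),\qquad R_n=R_n^\tau-\E[\xi Y]+O(N\Delta^2\log^2N).
\end{equation}
For a pair $(s,t)$ with $m:=t-s>\tau$ and $s':=n-t$, define
$$
H_i(s,m,s'):=\E\bigl[\xi^i;\,(s,t)\text{ is a leading loop}\bigr],\qquad i=0,1.
$$
We split the sums of $H_0$ and $H_1$ over all pairs at $m_0:=N^{1-\varepsilon/(2d)}$.

\emph{Loops with $m\le m_0$.} Let $s\ge3L$. Apply \eqref{eq:cut} with the single marked step $[s-\rho,s-\rho+1]$, and discard the negligible terms whose block is longer than $L$. The path then begins with a complementary piece of some length $m_1\ge L$. This piece has no influence on the event in $H_i$, and its displacement is symmetric. After summation over it, the variables $s$ and $n$ enter only through $u^\tau_{m_1}/u_n^\tau$ and $R^\tau_{m_1}-R^\tau_n$. By \eqref{eq:affine} these change negligibly when $m_1$ and $n$ both increase by one. So
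$$
H_i(s+1,m,s')-H_i(s,m,s')\quad\text{is negligible for }s\ge3L.
$$
Marking instead the last step of the window of $t$, we get the same statement for the variable $s'$.

Let $s_0:=\lceil3L\rceil$. We use the second statement for $s<s_0$ and the first for $s\ge s_0$. It follows that, when $n$ increases by one, $\sum_sH_i(s,m,n-m-s)$ increases by $H_i(s_0,m,n+1-m-s_0)$, and that this increment does not depend on $n$, all up to negligible errors. Thus the contribution of all $m\le m_0$ is an affine function of $n\in[N,4N]$, up to a negligible error.

\emph{Loops with $m>m_0$.} By Corollary~\ref{cor:bounds}, $H_0\le Cm^{-d/2}$. Moreover,
\begin{equation}\label{eq:m0}
\sum_{m>m_0}m^{-d/2}\le CN^{1-d/2+\varepsilon/4}.
\end{equation}
So the pairs with $\min(s,s')<3L$ contribute $O(N^{2-d/2-3\varepsilon/4})$ to $\E Y$. Their contribution to $\E[\xi Y]$ is bounded by $CN\log^2N$ times this bound.

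For the other pairs mark the first and the last steps of both windows. By Lemmas~\ref{lem:lines} and~\ref{lem:cut}, we may assume that the blocks and the pieces inside the windows have size at most $L$. The path then consists of two pointed paths with weights $W^\tau_\rho$ and of three links with lengths $m_1,m_2,m_3\ge L$, where $m_2=m+O(L)$. The pair $(s,t)$ is a leading loop if and only if $\eta_\rho=1$ on the two windows and the middle link has a prescribed displacement $y$. Here $|y|^2\le CL$, and $(m_2,y)\in\Lambda$ exactly when $m$ is even. By \eqref{eq:llt},
$$
u^\tau_{m_2}(y)=2Z\,\one\{m\text{ is even}\}(2\pi\sigma_\tau^2m)^{-d/2}+O(N^{-\varepsilon/2}m^{-d/2}).
$$
The numbers $u^\tau_{m_1}$, $u^\tau_{m_3}$ and $u^\tau_n$ equal $Z+O(N^{-\varepsilon})$. Since $\omega_s=\omega_t$, the average of $\xi$ over the two outer links is
$$
R^\tau_{m_1}+R^\tau_{m_3}-R_n^\tau+O(L)=-d\sigma_\tau^2m+O(L).
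$$
Summing over the pointed paths and using \eqref{eq:W}, we arrive at
$$
H_i(s,m,s')=2\lambda_N\one\{m\text{ is even}\}(-d\sigma_\tau^2m)^im^{-d/2}+O(N^{i-\varepsilon/2}m^{-d/2}),
$$
where $\lambda_N:=Z^2K^\tau_\rho(2\pi\sigma_\tau^2)^{-d/2}$. By Lemma~\ref{lem:v}, $\lambda_N\to\lambda$. In view of \eqref{eq:m0}, the loops with $m>m_0$ contribute to $\E[\xi^iY]$ the amount
$$
\lambda_N(-d\sigma^2_\tau)^i\int_{m_0}^n(n-m)m^{i-d/2}\,dm+O(N^{i+2-d/2-\varepsilon/4}).
$$
The second derivative of this integral in $n$ is $n^{i-d/2}$.

We insert these results in \eqref{eq:oneloop}. With affine functions $g_N$ and $\tilde g_N$ we obtain, for $N\le n\le4N$,
\begin{align*}
\log u_n&=g_N(n)-\frac{4\lambda_N}{(d-2)(d-4)}n^{2-d/2}+O(N^{2-d/2-\varepsilon/4}),\\
R_n&=\tilde g_N(n)+d\sigma_\tau^2\lambda_N\,r_d(n)+O(N^{3-d/2-\varepsilon/4}).
\end{align*}
By Lemma~\ref{lem:glue}, the same formulas hold for all large $n$ with fixed affine functions, with $\lambda$ and $D$ in place of $\lambda_N$ and $d\sigma_\tau^2$, and with $\varepsilon/5$ in place of $\varepsilon/4$. By \eqref{eq:HS}, the first affine function is $\log A$ and the second has slope $D$. Finally, $u_n$ and $R_n$ have expansions in half-integer powers and logarithms by Theorem~\ref{thm:exp}. This improves the error terms to those in \eqref{eq:c1} and \eqref{eq:R1}.\qed

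\subsection{Proof of Theorem~\ref{thm:alt}}\label{sec:alt}
Let $f_m:=\sum_{|\omega|=m}f(\omega)$. For a lace with $\nu$ edges, some line has length at least $m/(2\nu)$. Its length and displacement are determined by the other lines. By (D) and Corollary~\ref{cor:bounds},
$$
|f_m|\le C\sum_{\nu\ge1}\nu\kappa^\nu(m/\nu)^{-d/2}\le Cm^{-d/2}.
$$
By \eqref{eq:renewal}, $\sum_nu_n\zeta^n=1/F(\zeta)$ with $F(\zeta):=1-\sum_mf_m\zeta^m$. Since $u_n\to A$, we have $F(\zeta)=(1-\zeta)F_1(\zeta)$ with $F_1(1)=1/A$. By Lemma~\ref{lem:zeros} below, $F_1$ has no zeros in the closed unit disc.

Let $\mathcal A$ be the class of power series with coefficients $O(n^{1-d/2})$. As $d/2-1>1$, it is an algebra. It contains the reciprocal of each of its elements without zeros in the closed unit disc. This is Wiener's lemma with polynomial weights, see \cite[Section 4]{Gou}. Since $F_1,F'\in\mathcal A$,
$$
\frac{d}{d\zeta}\,\frac{(1-\zeta)^2}{F(\zeta)}=-\frac2{F_1(\zeta)}-\frac{F'(\zeta)}{F_1(\zeta)^2}\in\mathcal A.
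$$
In other words, $u_n-2u_{n-1}+u_{n-2}=O(n^{-d/2})$.

We take this second difference term by term in \eqref{eq:exp}. By \eqref{eq:c1}, the non-alternating part gives $O(n^{-d/2})$. The leading alternating term, if there is one, is asymptotically multiplied by $4$. Hence it is $O(n^{-d/2})$, which is the first claim. Taking differences in the expansion of $\log u_n$, we now get
$$
\log\frac{u_{n+1}}{u_n}\sim\frac{2\lambda}{d-2}\,n^{1-d/2},\qquad\log\frac{c_{n+3}}{c_{n+1}}-\log\frac{c_{n+2}}{c_n}\sim-2\lambda n^{-d/2}.
$$
This proves the other two claims.\qed

\section{Proofs of Propositions~\ref{prop:pole} and~\ref{prop:edge}}\label{sec:props}
Define
$$
F^\tau(\zeta,p):=1-\sum_\omega f^\tau(\omega)\zeta^{|\omega|}\cos(p\cdot x(\omega)).
$$
By Lemma~\ref{lem:blocks}, this series and its derivative in $\zeta$ converge absolutely for $|\zeta|\le e^{\delta_0/\tau}$. By \eqref{eq:renewal}, $\sum_m\hat u^\tau_m(p)\zeta^m=1/F^\tau(\zeta,p)$ for small $|\zeta|$, and for all $|\zeta|<1$ if $\tau=\infty$. Note also that $F^\tau(-\zeta,p+\bpi)=F^\tau(\zeta,p)$.

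\begin{lemma}\label{lem:zeros}
The only zeros of $F^\infty$ with $|\zeta|\le1$ are $(1,0)$ and $(-1,\bpi)$.
\end{lemma}
\begin{proof}
There are no zeros with $|\zeta|<1$. If $F^\infty(\zeta,p)=0$ and $|\zeta|=1$ then $|F^\infty(t\zeta,p)|\le C(1-t)$ for $0<t<1$. So the Abel means of $\hat u_n(p)\zeta^n$ do not tend to zero. Since $u_n\to A$, for $p\in\{0,\bpi\}$ this happens only at the two stated points. It remains to show that $\hat u_n(p)\to0$ for all other $p$.

We first recall why $A\le1+B$, following Bovier, Felder and Fr\"ohlich \cite{BFF}. Take two self-avoiding paths of total length $n$, and cut both at the last vertex of the first path that lies on the second. The two tails form a self-avoiding path with a distinguished vertex. Thus
$$
\sum_{i+j=n}u_iu_j\le\sum_{i+j\le n}\sum_xu_i(x)u_j(x)\,(n-i-j+1)u_{n-i-j}.
$$
Dividing by $n$, we get $A^2\le(1+B)A$. As $\mu\ge d$, it follows from \eqref{eq:bubble} that $2A<\mu$.

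Let $p\notin\{0,\bpi\}$. Then there are orthogonal unit vectors $e_+,e_-\in\Z^d$ with $e^{ip\cdot e_+}\neq e^{ip\cdot e_-}$. Let $X^\pm_t$ be the indicator that the $t$-th step of $\omega$ is $e_\pm$ and that the path stays self-avoiding when this step is replaced by $e_\mp$. The replacement is a bijection between the two events. So the averages $\bar X^\pm:=n^{-1}\sum_tX^\pm_t$ satisfy
\begin{equation}\label{eq:switch}
\E_n\bigl[e^{ip\cdot\omega_n}\bar X^+\bigr]=e^{ip\cdot(e_+-e_-)}\,\E_n\bigl[e^{ip\cdot\omega_n}\bar X^-\bigr],
\end{equation}
and they have a common mean $\vartheta_n$.

If in the definition of $X_t^\pm$ we test self-avoidance only on $[t-\rho,t+\rho]$, the value changes with probability at most $C\sum_{i+j\ge\rho}(u_i*u_j)(e_+)$. By \eqref{eq:bubble} this vanishes as $\rho\to\infty$. Lemma~\ref{lem:mix} therefore implies that $\E_n|\bar X^\pm-\vartheta_n|\to0$.

Call a step admissible for a pair of self-avoiding paths of lengths $t-1$ and $n-t$ if it joins them into a self-avoiding path. The pairs with at most two admissible steps produce at most $2c_{t-1}c_{n-t}$ paths. This number is $(2A/\mu+o(1))c_n$ as $t,n-t\to\infty$. In every other self-avoiding path the $t$-th step can be replaced by an orthogonal one. By symmetry, $\liminf\vartheta_n\ge(1-2A/\mu)/(2d)^2>0$. Now \eqref{eq:switch} yields $\E_ne^{ip\cdot\omega_n}\to0$.
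\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pole}]
Comparing \eqref{eq:HS} with the behaviour of $1/F^\infty$ and of its second derivatives at $p=0$ as $\zeta\uparrow1$, we find
$$
\sum_\omega f(\omega)=1,\qquad\sum_\omega|\omega|f(\omega)=\frac1A,\qquad\sum_\omega|x(\omega)|^2f(\omega)=\frac DA.
$$
By Lemma~\ref{lem:blocks}, replacing $f$ by $f^\tau$ changes the first sum by $O(\tau^{-4/3})$ and the other two by $O(\tau^{-1/3})$. For $|\zeta|\le e^{\delta_0/\tau}$ and real $y$,
$$
\bigl|\zeta^m\cos y-1-m(\zeta-1)+y^2/2\bigr|\le Ce^{\delta_0m/\tau}\bigl(m|1-\zeta|+y^2\bigr)^{5/4}.
$$
Since $5/4<4/3$, Lemma~\ref{lem:blocks} gives
\begin{equation}\label{eq:F}
F^\tau(\zeta,p)=\frac{\zeta_p-\zeta}A+O\bigl((|1-\zeta|+|p|^2+1/\tau)^{5/4}\bigr),\qquad\zeta_p:=1+\frac{\sigma^2|p|^2}2.
\end{equation}
The same lemma shows that $F^\tau(\zeta,p)-F^\infty(\zeta/\max(1,|\zeta|),p)=O(1/\tau)$ in this disc. So, by Lemma~\ref{lem:zeros}, for large $\tau$ the function $F^\tau$ is bounded away from zero outside any fixed neighbourhoods of $(1,0)$ and $(-1,\bpi)$.

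Set $p_0:=\sqrt{\delta_0}/\sigma$. Consider the two regions
$$
\{|p|\ge p_0/\sqrt\tau,\ |\zeta|\le1+\delta_0/(4\tau)\},\qquad\{|p|\le p_0/\sqrt\tau,\ |\zeta|=1+\delta_0/\tau\}.
$$
In both of them $|\zeta_p-\zeta|\ge c(|p|^2+1/\tau)$, and hence also $|\zeta_p-\zeta|\ge c(|1-\zeta|+|p|^2+1/\tau)$. Fix a small $\delta_1>0$. Where $|1-\zeta|\le\delta_1$ and $|p|\le\delta_1$ in these regions, the error in \eqref{eq:F} is at most half of the main term. By this bound and the symmetry of $F^\tau$, for $p$ as in (ii) we have $|F^\tau|\ge c/\tau$ in the disc $|\zeta|\le1+\delta_0/(4\tau)$. Cauchy's estimate proves (ii).

For $|p|\le p_0/\sqrt\tau$ the main term of \eqref{eq:F} also dominates on the arc $|1-\zeta|=\delta_1$. By Rouch\'e's theorem, $F^\tau(\cdot,p)$ has exactly one zero in the disc $|\zeta|\le1+\delta_0/\tau$, and this zero is simple. We denote it by $e^{E_\tau(p)}$, and we let $Z_\tau(p)$ be the value of $-1/(\zeta\partial_\zeta F^\tau)$ there. The residue theorem gives
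$$
\hat u^\tau_m(p)=Z_\tau(p)e^{-mE_\tau(p)}+\frac1{2\pi i}\oint_{|\zeta|=1+\delta_0/\tau}\frac{d\zeta}{\zeta^{m+1}F^\tau(\zeta,p)}.
$$
On the contour $|F^\tau|\ge c/\tau$, and the first two derivatives of $F^\tau$ in $p$ are bounded. This proves the estimates in (i).

Finally, consider the real function $\Phi_\tau(z,q):=\tau F^\tau(e^{z/\tau},q/\sqrt\tau)$ for real $|z|\le\delta_0$ and $|q|\le2p_0$. By \eqref{eq:F} it converges uniformly to $(\sigma^2|q|^2/2-z)/A$. If $j+|\alpha|/2\ge1$ then, by Lemma~\ref{lem:blocks},
$$
|\partial_z^j\partial_q^\alpha\Phi_\tau|\le\sum_\omega S(\omega)\bigl(S(\omega)/\tau\bigr)^{j+|\alpha|/2-1}|f^\tau(\omega)|e^{\delta_0|\omega|/\tau}\le C_{j,\alpha}.
$$
So $\Phi_\tau$ converges with all derivatives. By the implicit function theorem, for $|q|\le p_0$ it has a real zero $z_\tau(q)$ which converges to $\sigma^2|q|^2/2\in[0,\delta_0/2]$ with all derivatives. By uniqueness, $z_\tau(q)=\tau E_\tau(q/\sqrt\tau)$, and $Z_\tau(q/\sqrt\tau)=-1/\partial_z\Phi_\tau(z_\tau(q),q)$. Uniqueness also gives the symmetry of these functions. Since $\Phi_\tau(0,0)=O(\tau^{-1/3})$, we have $z_\tau(0)=O(\tau^{-1/3})$. This completes the proof of (i) and (iii).
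\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:edge}]
We use the Fourier inversion formula. By Proposition~\ref{prop:pole}, for $|p|\le p_0/\sqrt\tau$ and large $\tau$,
$$
E_\tau(p)\ge E_\tau(0)+\frac{\sigma^2|p|^2}4,\qquad\tilde E(p):=E_\tau(p)-\frac{\sigma_\tau^2|p|^2}2=O(\tau^{-4/3}+\tau|p|^4).
$$
Hence the points $p$ at distance more than $m^{-1/2}\log\tau$ from $\{0,\bpi\}$ contribute less than any power of $1/\tau$. Since $\hat u_m^\tau(p+\bpi)=(-1)^m\hat u^\tau_m(p)$, the two remaining balls together give $2\cdot\one_\Lambda(m,x)$ times the contribution of the ball around $0$. On that ball we may replace $\hat u^\tau_m(p)$ by
$$
Z_\tau(p)\,e^{-m\tilde E(p)}\,e^{-m\sigma_\tau^2|p|^2/2}.
$$
There both $\tau|p|^2$ and $m|\tilde E(p)|$ are bounded by a fixed negative power of $\tau$. In particular,
$$
Z_\tau(p)e^{-m\tilde E(p)}=Z_\tau(0)+O\bigl(\tau|p|^2+m\tau|p|^4+\tau^{-1/12}\bigr),
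$$
and integration gives \eqref{eq:llt}.

By Proposition~\ref{prop:pole}(iii), the Taylor polynomials of degree $K$ of $Z_\tau$ and $\tau\tilde E$ have errors $O((\tau|p|^2)^{K/2})$. We insert them and expand the exponential $e^{-m\tilde E}$ to order $K$. For large $K$ this replaces $Z_\tau e^{-m\tilde E}$, with an error $O(\tau^{-M-2d})$, by a polynomial $P(m,p)$. This polynomial is even in $p$, has bounded degree and has coefficients $O(\tau^C)$. Extending the integral to $\R^d$, we obtain, uniformly in $x$,
$$
u^\tau_m(x)=2\cdot\one_\Lambda(m,x)\,P(m,i\nabla_x)\varphi_m(x)+O(\tau^{-M-2d}).
$$
The main term has the required form. We sum the error over $|x|\le\tau^{5/4}$. For the other $x$ we have $u_m^\tau(x)=0$, and the sum of the absolute values of the main terms is exponentially small in $\tau$. This proves \eqref{eq:edge}.
\end{proof}

\end{document}
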